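\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Hg}{\mathcal{H}_g}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}

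\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[Hecke orbits and isogenous fibres]{Isogeny estimates for Hecke orbits, and isogenous fibres in two families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an isogeny estimate of Masser--W\"ustholz type on every Shimura variety of abelian type. Two algebraic points in the same Hecke orbit are linked by a Hecke correspondence whose complexity is polynomial in their degree and logarithmic height, with constants independent of the orbit. In particular the isogeny theorem holds for polarised isogenies. We also prove the Zilber--Pink conjecture for isogenous pairs on two classes of subvarieties of $\Ag\times\Ag$: asymmetric subvarieties of any dimension, and products of two curves whose Hodge bundles have different normalised Harder--Narasimhan slopes. The first case extends a theorem of Orr on curves and abelian varieties with trivial endomorphism ring.
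\end{abstract}

\maketitle

\section{Introduction}

Let $(G,X)$ be a Shimura datum of abelian type and let $S=\Gamma\backslash X^+$ be a connected component of an associated Shimura variety, defined over a number field~$k$. Let $h$ be a logarithmic Weil height on $S$, attached to an ample line bundle on the Baily--Borel compactification. Fix an embedding $G\subset\GL_n$. For $\gamma\in G(\Q)_+$, write $\den(\gamma)$ for the least common denominator of the entries of $\gamma$ and~$\gamma^{-1}$, and $T_\gamma\subset S\times S$ for the image of the graph of $\gamma\colon X^+\to X^+$. Two points are in the same \textbf{Hecke orbit} if they form a point of some~$T_\gamma$. Our first result bounds the smallest such~$\gamma$.

\begin{theorem}\label{thm:hecke}
There is a constant $\kappa$, depending only on the data above, with the following property. If $s,t\in S(\Qb)$ are in the same Hecke orbit, then $(s,t)\in T_\gamma$ for some $\gamma\in G(\Q)_+$ with
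\[ \den(\gamma)\le \max\bigl(2,\,[k(s,t):k],\,h(s)\bigr)^{\kappa}. \]
\end{theorem}

An isogeny $f\colon(A,\lambda)\to(B,\mu)$ of principally polarised abelian varieties is \textbf{polarised} if $f^*\mu\in\Z\lambda$. We write $h_F$ for the stable Faltings height.

\begin{corollary}\label{cor:polarised}
Let $A$ and $B$ be principally polarised abelian varieties of dimension~$g$ over a number field~$K$. If there is a polarised isogeny $A\to B$ over~$\Qb$, then there is one of degree at most $\max(2,[K:\Q],h_F(A))^{\kappa}$, where $\kappa$ depends only on~$g$.
\end{corollary}

Our other results concern unlikely intersections. Let $\Ag$ be the moduli space of principally polarised abelian varieties of dimension~$g$, and let $\Sigma\subset\Ag\times\Ag$ be the set of complex points $(s,t)$ such that $A_s$ and $A_t$ are isogenous, by an isogeny which need not be polarised. A subvariety is \textbf{Hodge generic} if it lies in no proper special subvariety. Each point of $\Sigma$ lies on a special subvariety of dimension at most $\dim\Ag$ (see \cite[section~2.5]{Orr15}), so the Zilber--Pink conjecture \cite{Pink} predicts the following.

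\begin{conjecture}\label{conj}
Let $V\subset\Ag\times\Ag$ be an irreducible Hodge generic subvariety with $\dim V<\dim\Ag$. Then $V\cap\Sigma$ is not Zariski dense in~$V$.
\end{conjecture}

Let $L_1$ and $L_2$ be the pullbacks of the Hodge $\Q$-line bundle to the square of the Baily--Borel compactification of~$\Ag$. Call $V$ \textbf{asymmetric} if $L_1-L_2$ or $L_2-L_1$ is big on its closure. A curve is asymmetric when $L_1$ and $L_2$ have different degrees on it. In dimension~$r$ it suffices that $L_1^r\cdot V>r\,L_1^{r-1}L_2\cdot V$ \cite[Theorem~2.2.15]{Laz}. This holds, for instance, for complete intersections of hypersurfaces whose classes are multiples of $L_1+bL_2$ with $b\ge(\dim\Ag)^2$.

\begin{theorem}\label{thm:asym}
Conjecture~\ref{conj} holds if $V$ is asymmetric and defined over~$\Qb$.
\end{theorem}

A product of two curves is never asymmetric, and for it we use a finer invariant. Let $C\subset\Ag$ be an irreducible curve. After passing to a finite cover, the corresponding family extends to a semiabelian scheme over a smooth projective curve. Let $E$ be its bundle of invariant differentials. List the Harder--Narasimhan slopes of~$E$ in decreasing order, with multiplicity, and divide them by $\deg E>0$. This gives the \textbf{normalised slopes} $\mu(C)\in\Q^g$, which do not depend on the cover.

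\begin{theorem}\label{thm:curves}
Let $g\ge2$, and let $C_1,C_2\subset\Ag$ be irreducible Hodge generic curves defined over~$\Qb$. If $\mu(C_1)\ne\mu(C_2)$, then $(C_1\times C_2)\cap\Sigma$ is finite.
\end{theorem}

\begin{corollary}\label{cor:example}
Let $g\ge2$ and let $f_1,f_2\in\Qb[x]$ have degree $2g+1$. Suppose that $f_1$ has distinct roots and that $f_2$ has $2g$ distinct critical values. Then there are only finitely many $(t,u)\in\C^2$ for which the curves
\[ y^2=f_1(x)(x-t)\qquad\text{and}\qquad y^2=f_2(x)-u \]
have genus $g$ and isogenous Jacobians.
\end{corollary}

The theorem of Masser and W\"ustholz \cite{MW93} produces an isogeny of small degree, but this isogeny may fail to be polarised even when a polarised one exists. It therefore gives Corollary~\ref{cor:polarised} directly only in cases such as $\End A=\Z$. Orr \cite{Orr17} showed how to pass to a polarised isogeny, with constants depending on~$A$. On Shimura varieties of abelian type, Richard and Yafaev \cite{RY} proved polynomial lower bounds for Galois orbits in the Hecke orbit of a fixed point, again with constants depending on that point; see also \cite[Corollary~4.8]{Baldi}. What is new in Theorem~\ref{thm:hecke} is the uniformity in the orbit. A different extension of the Masser--W\"ustholz estimates, to discriminants of lattices of Hodge tensors, appears in~\cite{BBDU}.

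Asymmetry was used for curves in products of modular curves by Habegger \cite{Hab} and by Habegger and Pila \cite{HP12}. Orr \cite[Theorem~1.3]{Orr21} proved Theorem~\ref{thm:asym} for $\dim V=1$, for the points of $\Sigma$ with $\End A_s=\Z$. The recent proofs of the Zilber--Pink conjecture in $Y(1)^3$ \cite{Papas} and in $\mathcal{A}_2$ \cite{OpenAI} concern curves. We know of no earlier finiteness theorem for isogenies between the fibres of two independently varying Hodge generic families.

\medskip

All the proofs start from a small basis of $\Hom(A,B)\otimes\Q$, which is obtained in section~\ref{sec:prelim}. The main theorems are deduced in section~\ref{sec:main}. For Theorem~\ref{thm:hecke}, the basis defines a coset of a reductive group by equations of small height, and the rational points of this coset give the correspondences that we want. In section~\ref{sec:cosets} we show that such a coset has a rational point of small denominator. This uses Guo's theorem on torsors over valuation rings \cite{Guo} and the diameter bound of Mohammadi, Salehi Golsefidy and Thilmany \cite{MST}. The latter rests on a spectral gap, as do the search bounds of Li and Margulis for quadratic forms~\cite{LM}.

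Theorems~\ref{thm:asym} and~\ref{thm:curves} are proved by the Pila--Zannier method and do not use section~\ref{sec:cosets}. The new ingredient, in section~\ref{sec:heights}, is a height bound obtained by comparing all the arithmetic slopes of the cotangent spaces of two isogenous abelian varieties. The Faltings height records only their sum.

\medskip

We do not prove Conjecture~\ref{conj} in general. For example, the height bound says nothing about $C\times C$, or about two curves with semistable Hodge bundles. Theorem~\ref{thm:hecke} is limited to abelian type because its proof passes through abelian varieties.

\section{Shimura varieties and small homomorphisms}\label{sec:prelim}

This section fixes notation and puts known estimates into the form that we need. We regard $\Qb$ as a subfield of~$\C$, and all homomorphisms of abelian varieties are geometric. The letter $\kappa$ denotes a positive constant which may grow from one occurrence to the next. Both $\kappa$ and the constants implied by $\ll$ depend only on the data fixed in the statement concerned.

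\subsection{Shimura data}\label{ssec:data}

We follow \cite{Del79}. In particular $G(\Q)_+$ is the stabiliser in $G(\Q)$ of the component~$X^+$, and $\Gamma\subset G(\Q)_+$ is a congruence subgroup.

Let $\psi$ be the standard symplectic form on $\Z^{2g}$. A point $x$ of the Siegel space $\Hg$ is a complex structure $J_x\in\Sp_{2g}(\R)$ such that the quadratic form $q_x(v)=\psi(v,J_xv)$ is positive definite. The group $\GSp_{2g}(\R)^+$ acts by conjugation. The point $x$ gives a principally polarised abelian variety $A_x=(\R^{2g},J_x)/\Z^{2g}$, and
\[ \Hom(A_x,A_y)\otimes\Q=L(x,y):=\{f\in \mathrm{M}_{2g}(\Q): fJ_x=J_yf\}. \]
We write $\pi$ for the map $\Hg\to\Ag$ and also for its square.

Since $(G,X)$ is of abelian type, there are a sub-datum $(G_1,X_1)$ of some $(\GSp_{2g},\Hg^\pm)$ and a central isogeny $G_1^\der\to G^\der$ inducing an isomorphism of adjoint data. After twisting by an element of $G^{\ad}(\Q)$, this identifies $X^+$ with a component of~$X_1$, which we may take to lie in~$\Hg$. We write $\ad$ for both maps $G\to G^{\ad}$ and $G_1\to G^{\ad}$. For a small enough congruence subgroup $\Gamma_1\subset G_1^\der(\Q)_+$ we obtain morphisms
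\begin{equation}\label{eq:cover}
 S\longleftarrow\Gamma_1\backslash X^+\longrightarrow\Ag,
\end{equation}
the first finite and surjective. They are defined over~$\Qb$ \cite[section~2.7]{Del79}.

\subsection{Norms of homomorphisms}

On $\Ag$, let $h\ge1$ be a Galois-invariant Weil height attached to the Hodge $\Q$-line bundle. By \cite{Fal} (see also \cite[section~V.4]{FC}),
\begin{equation}\label{eq:faltings}
 |h(s)-h_F(A_s)|\ll\log(2h(s)).
\end{equation}
For $s,t\in\Ag(\Qb)$ put
\[ d=d(s,t)=[\Q(s,t):\Q],\qquad M=M(s,t)=\max(2,d,h(s)). \]
By adding level~$3$ structures, we see that $A_s$ and $A_t$ and their polarisations have models over a number field of degree $\ll d$.

For a homomorphism $f\colon A\to B$ of principally polarised abelian varieties, let $f^\dagger\colon B\to A$ be its adjoint for the polarisations, and put $\|f\|^2=\operatorname{Tr}(f^\dagger f\mid H_1(A,\Q))$. This is an integer, invariant under $\operatorname{Aut}(\C)$, and $\|f^\dagger\|=\|f\|$. For $f\colon A_x\to A_y$, the number $\|f\|$ is the Hilbert--Schmidt norm with respect to $q_x$ and~$q_y$.

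\begin{lemma}\label{lem:hom}
Let $(s,t)$ be an algebraic point of $\Sigma$. Then $|h(s)-h(t)|\ll\log M$. The space $\Hom(A_s,A_t)\otimes\Q$ has a basis of homomorphisms of norm at most $M^\kappa$, and there is an isogeny $A_s\to A_t$ of norm at most $M^\kappa$.
\end{lemma}

\begin{proof}
There is an isogeny of degree at most $M^\kappa$ by \cite{MW93}; see \cite[Th\'eor\`eme~1.4]{GR} for the dependence on the field. An isogeny $f$ changes $h_F$ by at most $\frac12\log\deg f$. With \eqref{eq:faltings}, this gives the first claim.

For a principally polarised abelian variety $A$ of fixed dimension over a number field~$K$, the lattice $(\End A,\|\cdot\|)$ has covolume at most $\max(2,[K:\Q],h_F(A))^\kappa$ (\cite{MW94}; see also \cite[Theorem~2.2 and Remark~4.2]{BBDU}). Apply this to $A_s\times A_t$. Nonzero endomorphisms have norm at least~$1$, so by Minkowski's second theorem all the successive minima are at most $M^\kappa$. Projecting onto the orthogonal summand $\Hom(A_s,A_t)$ gives a spanning set, from which we extract a basis $f_1,\dots,f_r$.

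The degree of $\sum a_if_i$ is a nonzero polynomial of degree $2g$ in the~$a_i$. It is therefore nonzero for some integers $0\le a_i\le2g$, which gives the isogeny.
\end{proof}

\subsection{Fundamental sets}

Fix $x_0\in X^+$. By reduction theory \cite[12.2 and 13.1]{Borel} we have
\[ G_1^\der(\R)=\Gamma_1\,C\,\omega\,A_0\,K_\infty. \]
Here $C$ is a finite set of rational points, $\omega$ and $K_\infty$ are compact, $A_0$ consists of real points of a $\Q$-split torus, and $\bigcup_{a\in A_0}a^{-1}\omega a$ is relatively compact. Thus $\cF=X^+\cap C\omega A_0K_\infty x_0$ meets every $\Gamma_1$-orbit in~$X^+$. For $G_1=\GSp_{2g}$ and $\Gamma_1=\Sp_{2g}(\Z)$, we take $\cF$ to be Siegel's fundamental domain, which is contained in a set of this form.

\begin{proposition}\label{prop:matrices}
Let $x,y\in\cF$, and suppose that $\pi(x,y)=(s,t)$ is an algebraic point of~$\Sigma$. Then $L(x,y)$ has a basis of integer matrices with entries bounded by $M^\kappa$. It also contains a nonsingular matrix of this kind.
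\end{proposition}

\begin{proof}
By Lemma~\ref{lem:hom}, it suffices to show that $q_x$ and $q_y$ lie between $M^{-\kappa}|\cdot|^2$ and $M^{\kappa}|\cdot|^2$, where $|\cdot|$ is the Euclidean norm. Since $h(t)\ll M$, the two cases are alike and we treat~$x$.

Masser's matrix lemma \cite{Aut} concerns a principally polarised $A$ over a number field. It says that the average, over the complex embeddings, of the inverse squared length of a shortest period is $\ll\max(1,h_F(A))$. Hence $q_x(v)\ge M^{-\kappa}$ for all nonzero $v\in\Z^{2g}$.

Write $x=cwak'x_0$ with $c\in C$, $w\in\omega$, $a\in A_0$ and $k'\in K_\infty$. Since $cwak'=ca\,(a^{-1}wa)k'$, the form $q_x(v)$ is within constant factors of $|a^{-1}c^{-1}v|^2$. Choose a basis of $\Q^{2g}$ which diagonalises the split torus, and let $v$ be a fixed integral multiple of the image under $c$ of a basis vector. The lower bound for $q_x(v)$ shows that every eigenvalue of $a$ has absolute value at most $M^\kappa$. As $\det a=1$, the same holds for~$a^{-1}$.
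\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\subsection{The two ingredients}

We deduce the theorems from two propositions, which are proved in sections \ref{sec:cosets} and~\ref{sec:heights} respectively.

Let $G\subset\GL_n$ be a linear algebraic group over~$\Q$. Let $P$ be a quasi-projective $\Q$-variety with a multiplicative height $H\ge2$, and let $\cT\subset P\times G$ be a constructible set defined over~$\Q$. Call $b\in P(\Q)$ \textbf{admissible} if $\cT_b(\Qb)=\gamma_0Z(\Qb)$, where $\gamma_0\in G(\Q)$ and $Z\subset G$ is a $\Q$-subgroup such that $Z^\circ$ is reductive and $(Z^\circ)^\der(\R)$ is compact.

\begin{proposition}\label{prop:coset}
For each admissible $b$ there is $\gamma\in\cT_b(\Q)$ with $\den(\gamma)\le H(b)^\kappa$.
\end{proposition}

\begin{proposition}\label{prop:height}
The bound $h(s)\ll\log(2d(s,t))$ holds for the algebraic points $(s,t)$ of $\Sigma$ which lie in
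\begin{enumerate}
\item[(a)] a suitable dense open subset of $V$, if $V$ is asymmetric and defined over~$\Qb$;
\item[(b)] $C_1\times C_2$, if $C_1$ and $C_2$ are curves over $\Qb$ with $\mu(C_1)\neq\mu(C_2)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:hecke}}

We use the notation of section~\ref{ssec:data}. Let $P$ be the union of the Grassmannians of subspaces of $\mathrm{M}_{2g}$. For $L\in P$ put
\[ \cT_L=\{\gamma\in G:\ \ad\gamma\in\ad(G_1\cap L)\}, \]
the condition being read on geometric points. These sets are the fibres of a constructible subset of $P\times G$ defined over~$\Q$.

Lift $s$ and $t$ to points $x,y\in\cF$. By hypothesis $\gamma_0x=y$ for some $\gamma_0\in G(\Q)_+$.

\begin{lemma}\label{lem:transporter}
The abelian varieties $A_x$ and $A_y$ are isogenous. The point $L=L(x,y)$ of $P$ is admissible, and every $\gamma\in\cT_L(\Q)$ satisfies $\gamma x=y$.
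\end{lemma}

\begin{proof}
Choose $\gamma_1\in G_1(\Qb)$ with $\ad\gamma_1=\ad\gamma_0$. Conjugation by $\gamma_1$ is an automorphism $\theta$ of $G_1$, defined over $\Q$ because $\ad\gamma_0$ is rational. Let $\phi_x$ and $\phi_y$ be the homomorphisms from the Deligne torus to $G_{1,\R}$ given by $x$ and~$y$. Then $\theta\circ\phi_x$ and $\phi_y$ have the same composite with the map $G_1\to G^{\ad}\times G_1/G_1^\der$. This map has finite kernel, so $\theta\circ\phi_x=\phi_y$.

Let $M_x\subset G_1$ be the Mumford--Tate group of~$x$. A rational matrix $f$ lies in $L$ if and only if $fu=\theta(u)f$ for all $u\in M_x$. Hence $L\otimes\Qb$ is $\gamma_1$ times the commutant of~$M_x$. In particular the determinant does not vanish identically on~$L$, so $A_x$ and $A_y$ are isogenous.

Let $Z_1$ be the centraliser of $M_x$ in $G_1$. It has reductive identity component, because $M_x$ and $G_1$ are reductive. We have shown that $G_1\cap L=\gamma_1Z_1$. Thus $\cT_L=\gamma_0Z$, where $Z$ is the preimage of $\ad Z_1$ in~$G$, and $Z^\circ$ is reductive.

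The group $\ad Z$ centralises $\ad\circ\,\phi_x$, and $X\to X^{\ad}$ is injective. So $Z(\R)$ fixes~$x$, which proves the last claim. The stabiliser of $x$ in $G^{\ad}(\R)$ is compact and $(Z^\circ)^\der\to G^{\ad}$ has finite kernel. Therefore $(Z^\circ)^\der(\R)$ is compact.
\end{proof}

By \eqref{eq:cover}, the points $\pi(x)$ and $\pi(y)$ of $\Ag$ are algebraic, and
\[ M(\pi(x),\pi(y))\ll\max(2,[k(s,t):k],h(s)). \]
Proposition~\ref{prop:matrices} bounds the Pl\"ucker coordinates of $L$, giving $H(L)\le M^\kappa$. Proposition~\ref{prop:coset} then gives $\gamma\in\cT_L(\Q)$ with $\den(\gamma)\le M^\kappa$. Since $\gamma x=y$, we have $\gamma\in G(\Q)_+$ and $(s,t)\in T_\gamma$. This proves Theorem~\ref{thm:hecke}.

For Corollary~\ref{cor:polarised}, take $S=\Ag$ and use \eqref{eq:faltings}. The integer matrix $\den(\gamma)\gamma$ is a polarised isogeny. Its degree divides $\den(\gamma)^{4g}$, because $\den(\gamma)\gamma^{-1}$ is also integral. \qed

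\subsection{Point counting}

Put $m=\dim\Ag$. For an irreducible subvariety $W\subset\Ag^2$, let $\langle W\rangle$ be the smallest weakly special subvariety containing it, and put $\delta(W)=\dim\langle W\rangle-\dim W$. An irreducible subvariety $W$ of $V$ is \textbf{weakly optimal} if $\delta$ is strictly larger on every irreducible subvariety of $V$ which strictly contains~$W$. We use the following three results. Definability refers to the structure $\R_{\mathrm{an,exp}}$.

\begin{enumerate}
\item[(AS)] Let $U\subset\Hg^2$ be the germ of an irreducible analytic curve. Let $U^{\mathrm{Zar}}$ be its Zariski closure in the compact dual, and $W$ the Zariski closure of $\pi(U)$. Then $\delta(W)\le\dim U^{\mathrm{Zar}}-1$. This is the Ax--Schanuel theorem \cite[Theorem~1.1]{MPT}, applied in $\langle W\rangle$.
\item[(DR)] Given $V$, there are finitely many pre-special subvarieties $X_H\subset\Hg^2$, with splittings $X_H=X'\times X''$ over $\Q$, with the following property. For each weakly optimal $W\subset V$, we have $\langle W\rangle=\pi(X'\times\{x''\})$ for one of these splittings and some $x''\in X''$ \cite[Proposition~6.3]{DR}.
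\item[(HP)] Let $D\subset\R^a\times\R^b$ be definable and let $\epsilon>0$. There is a constant $c$ with the following property. Suppose that, for some $T\ge1$, more than $cT^\epsilon$ points $z\in\R^b$ occur in pairs $(f,z)\in D$ with $f$ rational of height at most~$T$. Then $D$ contains a definable path whose first projection is semialgebraic and whose second projection is non-constant \cite[Corollary~7.2]{HP16}.
\end{enumerate}

To allow isogenies which are not polarised, we count matrices in $\GL_{2g}$ rather than in $\GSp_{2g}$, as in \cite[section~3.2]{Orr15}.

\begin{proposition}\label{prop:count}
Let $V$ be as in Conjecture~\ref{conj} and defined over $\Qb$, and let $c>0$. The algebraic points $(s,t)\in V\cap\Sigma$ with $h(s)\le(2d(s,t))^c$ are not Zariski dense in~$V$.
\end{proposition}

\begin{proof}
Let $V_0$ be the union of the sets $V\cap\pi(X_H)$, over those $X_H\ne\Hg^2$ which occur in~(DR). It is a proper closed subset of $V$, because $V$ is Hodge generic. Choose a number field $k_0$ over which $V$ and $V_0$ are defined. By \cite{PS}, the set
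\[ D=\{(f,x,y)\in\GL_{2g}(\R)\times\cF^2:\ fJ_x=J_yf,\ \pi(x,y)\in V\setminus V_0\} \]
is definable.

Suppose that infinitely many of the points in the statement lie outside~$V_0$. By Lemma~\ref{lem:hom} and Northcott's theorem, their degrees $d$ are unbounded. Such a point has at least $d/[k_0:\Q]$ conjugates over~$k_0$. These all lie in $(V\setminus V_0)\cap\Sigma$ and satisfy $M\le(2d)^\kappa$. By Proposition~\ref{prop:matrices}, each conjugate comes from a point $(f,x,y)\in D$ in which $f$ is an integer matrix of height at most $(2d)^\kappa$.

Apply (HP) with $\epsilon=1/(2\kappa)$ and $d$ large. We obtain a path $(f(u),x(u),y(u))$ in $D$ with $f$ semialgebraic. After shrinking the interval, we may assume that the path is real analytic and that $(x(u),y(u))$ has nonzero derivative. Let $U$ be the complex analytic germ obtained by continuing $(x(u),y(u))$, and let $W$ be the Zariski closure of $\pi(U)$. Then $W\subset V$, $W\not\subset V_0$ and $\dim W>0$.

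Embed $\Hg$ in the Lagrangian Grassmannian by sending $x$ to the $(-i)$-eigenspace $F_x$ of~$J_x$. Along the path we have $F_{y(u)}=f(u)F_{x(u)}$, and the matrices $f(u)$ lie in a subvariety of $\GL_{2g}(\C)$ of dimension at most~$1$. Hence $\dim U^{\mathrm{Zar}}\le m+1$. If $x(u)$ or $y(u)$ is constant, then $\dim U^{\mathrm{Zar}}\le1$. By (AS), we have $\delta(W)\le m$ in general, and $\delta(W)=0$ in the latter case.

Choose a weakly optimal $W'\subset V$ containing $W$, with $\delta(W')\le\delta(W)$. Since $W'\not\subset V_0$, the variety $\langle W'\rangle$ comes from a splitting of $\Hg^2$ itself. So it is either $\Ag^2$ or a fibre of one of the two projections. In the first case $\delta(W')\ge2m-\dim V>m$, which is impossible. In the second case $x(u)$ or $y(u)$ is constant, so $\delta(W')=0$. Then $\dim W'=m>\dim V$, which is also impossible.
\end{proof}

\subsection{End of the proofs of Theorems~\ref{thm:asym} and~\ref{thm:curves}}

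Suppose that $V$ is defined over~$\Qb$. An isogeny at a complex point of $V$ spreads out over a dense open subset of the $\Qb$-Zariski closure of that point. So the algebraic points are Zariski dense in $V\cap\Sigma$. Theorem~\ref{thm:asym} now follows from Propositions \ref{prop:height}(a) and~\ref{prop:count}.

For Theorem~\ref{thm:curves}, suppose that the Zariski closure of $(C_1\times C_2)\cap\Sigma$ has a component $V$ of positive dimension. Then $V$ is defined over $\Qb$ and $\dim V\le2<m$. By Propositions \ref{prop:height}(b) and~\ref{prop:count}, it is not Hodge generic.

If one projection of $V$ is a point, then one of the $C_i$ contains infinitely many points of a single isogeny class. By \cite[Theorem~1.2]{Orr15}, that curve is weakly special. This is impossible, since the only Hodge generic weakly special subvarieties of $\Ag$ are points and $\Ag$ itself.

Otherwise $V$ dominates $C_1$ and $C_2$, so it lies in a proper special subvariety which surjects onto both copies of~$\Ag$. By Goursat's lemma, and because every automorphism of $\mathrm{PGSp}_{2g}$ is inner, this subvariety is a Hecke correspondence. Hence $V\subset\Sigma$, and Proposition~\ref{prop:height}(b) applies to every algebraic point of~$V$. By Lemma~\ref{lem:hom} and Northcott's theorem, $V$ has only finitely many points of each degree. This contradicts $\dim V>0$. \qed

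\section{Rational points on cosets of reductive groups}\label{sec:cosets}

\subsection{Notation and outline of proof}

Every affine $\Q$-variety $Y$ in this section comes with a fixed closed embedding in affine space. For $y\in Y(\Q_p)$ put $\|y\|_p=\max(1,\max_i|y_i|_p)$, and for $y\in Y(\A_f)$ put $\den(y)=\prod_p\|y_p\|_p$. For $G\subset\GL_n$, embedded by $\gamma\mapsto(\gamma,\gamma^{-1})$, this extends the earlier definition.

A morphism $\varphi$ of affine varieties satisfies $\den(\varphi(y))\le(2\den(y))^\kappa$. A morphism of quasi-projective varieties satisfies $H(\varphi(b))\le H(b)^\kappa$, and also $H(b)\le H(\varphi(b))^\kappa$ if it is quasi-finite. Reductive group schemes have connected fibres. To \textbf{shrink} an irreducible variety $P$ means to replace it by a dense affine open subset.

Given $b\in P(\Q)$, call an adelic point lying over $b$ \textbf{small} if its denominator is at most $H(b)^\kappa$. We shall find a small adelic point $t$ of the coset. It differs from a given rational point by an adelic point $z$ of the group. We then show that $z$ is the product of a rational point and a small point, treating tori and simply connected groups separately.

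\subsection{Adelic points of torsors}

\begin{lemma}\label{lem:local}
Let $P$ be an affine $\Q$-variety and let $\cT\to P$ be a torsor under a reductive $P$-group scheme. If $b\in P(\A_f)$ lifts to $\cT(\A_f)$, then it has a lift $t$ with $\den(t)\le(2\den(b))^\kappa$.
\end{lemma}

\begin{proof}
Spread out $P$, the group scheme, the torsor and the embeddings over some ring $\Z[1/a]$. For $b\in P(\Q_p)$ put $R(b)=\|b\|_p/|a|_p$. It suffices to show that a non-empty set $\cT_b(\Q_p)$ contains a point with $\|t\|_p\le R(b)^\kappa$, where $\kappa$ is independent of~$p$.

If $R(b)=1$, then $p\nmid a$ and $b\in P(\Z_p)$. By Lang's theorem and Hensel's lemma, $\cT_b$ has a $\Z_p$-point.

So if the assertion fails, there are primes $p_i$ and points $b_i\in P(\Q_{p_i})$, with $R_i=R(b_i)>1$, such that $\cT_{b_i}(\Q_{p_i})$ is non-empty but all its points have norm greater than $R_i^{\,i}$. Let $K$ be the ultraproduct of the fields $\Q_{p_i}$ for a non-principal ultrafilter. Let $\mathcal{O}\subset K$ consist of the classes $(x_i)$ for which there is an integer $j$ with $|x_i|_{p_i}\le R_i^{\,j}$ for almost all~$i$. This ring contains the ultraproduct of the rings $\Z_{p_i}$, so it is a valuation ring of~$K$. It also contains $1/a$ and the coordinates of $b=(b_i)$.

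Thus $\cT_b$ is a torsor under a reductive $\mathcal{O}$-group scheme, and it has a $K$-point. A generically trivial torsor under a reductive group scheme over a valuation ring is trivial \cite[Theorem~1.3]{Guo}. So $\cT_b$ has an $\mathcal{O}$-point. By \L o\'s's theorem, there is $j$ such that $\cT_{b_i}(\Q_{p_i})$ has a point of norm at most $R_i^{\,j}$ for almost all~$i$. Taking $i>j$ gives a contradiction.
\end{proof}

\subsection{Tori}

\begin{lemma}\label{lem:tori}
Let $P$ be an affine $\Q$-variety and $\cD$ a $P$-torus, split by a finite \'etale cover $P'\to P$. For $b\in P(\Q)$, every element of $\cD_b(\A_f)$ has the form $\gamma z$, with $\gamma\in\cD_b(\Q)\cap\cD_b(\R)^+$ and $z$ small.
\end{lemma}

\begin{proof}
Put $D=\cD_b$ and choose $b'\in P'(\Qb)$ above~$b$. Let $K$ be the Galois closure of $\Q(b',\sqrt{-1})$, with group~$\mathfrak{g}$. Its degree is bounded, and its absolute discriminant $\Delta$ is at most $H(b)^\kappa$ because $H(b')\le H(b)^\kappa$.

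A fixed trivialisation of $\cD$ over $P'$ gives a basis $\chi_1,\dots,\chi_r$ of the characters of~$D_K$. The matrices by which $\mathfrak{g}$ acts on this basis are values of a fixed locally constant function on $P'\times_PP'$, so they are bounded. For $z\in D(\A_f)$ put
\[ \size(z)=\prod_p\ \max_{j,\ w\mid p}\ \max\bigl(|\chi_j(z_p)|_w,\,|\chi_j(z_p)|_w^{-1}\bigr), \]
where $|\cdot|_w$ extends $|\cdot|_p$. This function is submultiplicative. The coordinates of $\cD$ are Laurent polynomials in the $\chi_j$ whose coefficients are regular functions on~$P'$. Hence $\den(z)\le(H(b)\size(z))^\kappa$.

Let $\mathrm{N}$ be the norm from $K$ to~$\Q$, and let $Y$ be the cocharacter lattice of~$D$. The quotient $Q=D(\A)/D(\Q)\,\mathrm{N}D(\A_K)$ is generated by the images of the local groups $D(\Q_v)/\mathrm{N}D(K_w)$. By Tate--Nakayama theory \cite{Tate}, the local group is $\widehat H^{-2}(\mathfrak{g}_w,Y)$, the group $Q$ embeds in $\widehat H^{-2}(\mathfrak{g},Y)$, and the map between them is corestriction. So the image of the local group depends only on the conjugacy class of the decomposition group~$\mathfrak{g}_w$.

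Each such class occurs at a prime $p\le\Delta^\kappa$. Indeed a non-cyclic decomposition group occurs only at primes dividing~$\Delta$, and every Frobenius class occurs at an unramified prime of this size by \cite{LMO}. We obtain a set $\Pi$ of boundedly many primes $p\le\Delta^\kappa$ such that
\begin{equation}\label{eq:tori}
 D(\A)=D(\Q)\cdot\prod_{p\in\Pi}D(\Q_p)\cdot\mathrm{N}D(\A_K).
\end{equation}

Let $p\in\Pi$ and $w\mid p$. The valuation at $w$, normalised to be $1$ on~$p$, maps $D(\Q_p)$ into $(Y\otimes\R)^{\mathfrak{g}_w}$. For $\lambda\in Y$, it sends the local norm of $\lambda(p)$ to $\sum_{\sigma\in\mathfrak{g}_w}\sigma\lambda$. As $\lambda$ runs over the basis dual to the~$\chi_j$, these vectors are bounded and span $(Y\otimes\R)^{\mathfrak{g}_w}$. So each element of $D(\Q_p)$ is a local norm times an element of size at most~$p^\kappa$.

Next, $D(\A_K)\cong(\A_K^\times)^r$, and every ideal class of $K$ contains an integral ideal of norm at most $\Delta^{1/2}$. Hence each element of $\mathrm{N}D(\A_K)$ is the product of a rational point, an element of $\mathrm{N}D(K\otimes\R)$ and a finite adelic point of size at most~$\Delta^\kappa$. Since $K$ is totally imaginary, $\mathrm{N}D(K\otimes\R)$ is contained in $D(\R)^+$.

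By \eqref{eq:tori}, every element of $D(\A)$ is therefore a product $\gamma\rho z$ with $\gamma\in D(\Q)$, $\rho\in D(\R)^+$ and $z\in D(\A_f)$ small. If the element has trivial real component, then $\gamma=\rho^{-1}$ in $D(\R)$.
\end{proof}

\subsection{Simply connected groups}

Let $Z\subset\SL_N$ be a semisimple simply connected $\Q$-group. Write $\hgt(Z)$ for the height of its Lie algebra as a subspace of $\mathfrak{sl}_N$. Let $\nu$ be the Haar measure giving $Z(\A)/Z(\Q)$ volume~$1$, and put
\[ \vol(Z)=\nu\bigl(Z(\A)\cap(\Xi\times\SL_N(\widehat\Z))\bigr)^{-1}, \]
where $\Xi$ is a fixed small neighbourhood of $1$ in $\SL_N(\R)$. For $z\in Z(\A)$, let $\hgt(z)$ be the maximum over nonzero $v\in\Q^N$ of $\prod_{p\le\infty}|z_pv|_p^{-1}$, using the maximum norm at each place. The following is part of \cite[Theorem~1.5]{MST}.

\begin{theorem}\label{thm:mst}
For each $z\in Z(\A)$ there is $\gamma\in Z(\Q)$ such that the finite part of $z\gamma$ has denominator $\ll\hgt(z)^\kappa\max(\hgt(Z),\vol(Z))^\kappa$. The constants depend only on~$N$.
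\end{theorem}

\begin{lemma}\label{lem:sc}
Let $\cZ$ be a semisimple simply connected group scheme over an irreducible $\Q$-variety~$P$. After shrinking $P$, the following holds for all $b\in P(\Q)$ such that $\cZ_b(\R)$ is compact. Every element of $\cZ_b(\A_f)$ has the form $\gamma z$ with $\gamma\in\cZ_b(\Q)$ and $z$ small.
\end{lemma}

\begin{proof}
Embed the generic fibre in some $\SL_N$. Being reductive, it is the stabiliser of a vector in a representation $W$ of $\SL_N$ \cite[section~7]{Borel}. After shrinking $P$, there is a morphism $P\to W$ whose value at each $b$ has stabiliser $Z=\cZ_b$. Fix an $\SL_N(\Z)$-stable lattice in~$W$. Clearing denominators, we see that $Z$ is the stabiliser of a lattice vector $w$ of length at most $H^\kappa$, where $H=H(b)$. Also $\hgt(Z)\le H^\kappa$.

Averaging over the compact group $Z(\R)$ is a projection on the space of quadratic forms. Its image consists of the forms killed by $\operatorname{Lie}Z$, and its kernel is spanned by the images of the elements of $\operatorname{Lie}Z$. So it is given by a rational matrix of height at most $H^\kappa$. Averaging the standard form and clearing denominators, we obtain a $Z$-invariant positive definite form $q$ with integer matrix bounded by~$H^\kappa$.

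Let $z\in Z(\A_f)$. By strong approximation for $\SL_N$, we can write $z=u\beta$ with $u\in\SL_N(\widehat\Z)$ and $\beta\in\SL_N(\Q)$. Then $\beta q=u^{-1}q$ and $\beta w=u^{-1}w$ are integral. The form $\beta q$ is positive definite, with the same determinant as~$q$. We may multiply $\beta$ on the left by $\SL_N(\Z)$, so by Minkowski reduction we may assume that the matrix of $\beta q$ is bounded by~$H^\kappa$. The eigenvalues of $q$ and $\beta q$ then lie between $H^{-\kappa}$ and $H^\kappa$. Hence the entries of $\beta$ have real absolute value at most~$H^\kappa$. We draw two consequences.

First, extend $z$ by $1$ at the real place. For nonzero $v\in\Q^N$, the product formula gives
\[ \prod_{p\le\infty}|z_pv|_p=|v|_\infty\prod_{p<\infty}|\beta v|_p\ge|v|_\infty/|\beta v|_\infty\ge H^{-\kappa}. \]
Thus $\hgt(z)\le H^\kappa$.

Second, there are at most $H^\kappa$ possibilities for the lattice vector $\beta w$. This vector determines $\beta Z(\Q)$, and hence the double coset $K_ZzZ(\Q)$, where $K_Z=Z(\A_f)\cap\SL_N(\widehat\Z)$. So there are at most $H^\kappa$ double cosets, and $\nu(Z(\R)\times K_Z)\ge H^{-\kappa}$. Since $Z(\R)$ preserves~$q$, its entries are bounded by $H^\kappa$. It is therefore covered by at most $H^\kappa$ translates of $Z(\R)\cap\Xi$. Thus $\vol(Z)\le H^\kappa$.

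By Theorem~\ref{thm:mst}, $z\gamma$ is small for some $\gamma\in Z(\Q)$. The lemma follows on applying this to the inverse of the given element.
\end{proof}

\subsection{Reductive groups}

\begin{lemma}\label{lem:reductive}
Lemma~\ref{lem:sc} holds for any reductive group scheme $\cZ$, for those $b$ such that $\cZ_b^\der(\R)$ is compact.
\end{lemma}

\begin{proof}
The generic fibre has a central extension by an induced torus such that the derived group of the extension is simply connected \cite[section~1]{Kot}. Shrink $P$ so that this spreads out to an extension $\widetilde\cZ\to\cZ$ of the same kind. By Hilbert's Theorem~90 and Lang's theorem, $\widetilde\cZ_b(\A_f)\to\cZ_b(\A_f)$ is surjective. Images of small points are small, and $\widetilde\cZ_b^\der(\R)$ is still compact. So we may assume that $\cZ^\der$ is simply connected. Put $\cD=\cZ/\cZ^\der$, and shrink $P$ so that Lemmas \ref{lem:tori} and~\ref{lem:sc} apply to $\cD$ and $\cZ^\der$.

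Let $z\in\cZ_b(\A_f)$. By Lemma~\ref{lem:tori}, its image in $\cD_b(\A_f)$ is $\alpha e$, with $\alpha\in\cD_b(\Q)\cap\cD_b(\R)^+$ and $e$ small. The fibre of $\cZ_b$ over $\alpha$ is a $\cZ_b^\der$-torsor with a real point. By the Hasse principle for simply connected groups \cite[Theorem~6.6]{PR}, it has a rational point~$\gamma_1$.

Now $e$ lifts to $\gamma_1^{-1}z$. By Lemma~\ref{lem:local}, applied to the torsor $\cZ\to\cD$, it has a small lift~$z_1$. The element $\gamma_1^{-1}zz_1^{-1}$ lies in $\cZ_b^\der(\A_f)$, so by Lemma~\ref{lem:sc} it equals $\gamma_2z_2$ with $\gamma_2$ rational and $z_2$ small. Then $z=(\gamma_1\gamma_2)(z_2z_1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:coset}}

By noetherian induction, we may assume that $P$ is irreducible and that the admissible points are Zariski dense, and we may shrink $P$ at will. Admissible fibres are closed, so after shrinking we can replace $\cT$ by its Zariski closure without changing them.

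Consider the condition that a fibre of $\cT$ is a coset of its right stabiliser in~$G$, and that this stabiliser has reductive identity component. This condition is constructible and holds at the admissible points. It therefore holds at the generic point. The quotient of the generic fibre by the identity component of its stabiliser is finite \'etale over $\Q(P)$. After shrinking, we obtain a reductive subgroup scheme $\cZ\subset P\times G$ and a factorisation $\cT\to P'\to P$, in which $P'\to P$ is finite \'etale and $\cT\to P'$ is a torsor under $\cZ\times_PP'$. For admissible $b$, the fibre $\cZ_b$ is the group $Z^\circ$ of the definition.

Let $b$ be admissible, let $\gamma_0\in\cT_b(\Q)$, and let $b'\in P'(\Q)$ be the image of~$\gamma_0$. Then $\den(b')\le H(b)^\kappa$. By Lemma~\ref{lem:local} there is a small $t\in\cT(\A_f)$ above~$b'$. We have $t=\gamma_0z$ for some $z\in\cZ_b(\A_f)$. By Lemma~\ref{lem:reductive}, $z=\gamma z'$ with $\gamma\in\cZ_b(\Q)$ and $z'$ small. The point $\gamma_0\gamma=tz'^{-1}$ of $\cT_b$ is both rational and small. \qed

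\section{Heights of isogenous pairs}\label{sec:heights}

\subsection{Asymmetric subvarieties}

We prove Proposition~\ref{prop:height}(a). By Kodaira's lemma \cite[Proposition~2.2.6]{Laz}, there is a nonzero integer $a$ such that some multiple of $a(L_1-L_2)-(L_1+L_2)$ has a nonzero section on the closure of~$V$. Away from the zeros of this section,
\[ h(s)+h(t)\le|a|\cdot|h(s)-h(t)|+O(1). \]
At points of $\Sigma$, Lemma~\ref{lem:hom} gives $h(s)\ll\log M\le\log(2d)+\log h(s)$. Hence $h(s)\ll\log(2d)$. \qed

\subsection{Arithmetic and geometric slopes}

Let $A$ be a principally polarised abelian variety over~$\Qb$, and choose a number field $K$ over which it has semistable reduction. The invariant differentials of the N\'eron model form an $\mathcal{O}_K$-module $\omega_A$ of rank~$g$. At each complex place, the polarisation gives it a Hermitian metric. As in \cite{Bost}, a subspace $F\subset\omega_A\otimes\Qb$ has a normalised Arakelov degree $\adeg F$, computed from the saturated submodule that it defines over a large enough field. Put
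\[ \delta_j(A)=\sup\{\adeg F:\ \dim F=j\},\qquad 1\le j\le g. \]
These numbers are finite and independent of~$K$, and $\delta_g(A)$ differs from $h_F(A)$ by a constant.

\begin{lemma}\label{lem:slope-isogeny}
If $f\colon A\to B$ is an isogeny, then $|\delta_j(A)-\delta_j(B)|\le j\log\|f\|$.
\end{lemma}

\begin{proof}
The map $f^*\colon\omega_B\to\omega_A$ is injective and integral, and has operator norm at most $\|f\|$ at every complex place. So $\adeg f^*F\ge\adeg F-j\log\|f\|$ when $\dim F=j$. This gives one inequality, and $f^\dagger$ gives the other.
\end{proof}

For a curve $C\subset\Ag$ with $\mu(C)=(\mu_1,\dots,\mu_g)$, put $P_C(j)=\mu_1+\dots+\mu_j$. These values define a concave polygon from $(0,0)$ to $(g,1)$. The next proof uses the relation between slopes and nef classes on a projective bundle, as in Miyaoka~\cite{Miy}.

\begin{lemma}\label{lem:slope-curve}
Let $C$ be defined over $\Qb$ and let $\epsilon>0$. There is a constant $c$ such that, for all $s\in C(\Qb)$ and all~$j$,
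\[ \delta_j(A_s)\le(P_C(j)+\epsilon)h(s)+c. \]
If the polygon has a vertex at $j$, then also $\delta_j(A_s)\ge(P_C(j)-\epsilon)h(s)-c$.
\end{lemma}

\begin{proof}
We may ignore finitely many points~$s$. By Gabber's lemma \cite{Del85}, we can choose the smooth projective curve $B$ in the definition of $\mu(C)$, together with a projective model of $B$ over a ring of integers, so that the family extends to a semiabelian scheme over the model. Its invariant differentials form a vector bundle $\mathcal{E}$ on the model, with generic fibre~$E$. If $b\in B(\Qb)$ lies above~$s$, then $b^*\mathcal{E}=\omega_{A_s}$ as modules. The bundle $\det E$ is the pullback of the Hodge line bundle, so $h(s)$ is a Weil height of $b$ for this ample bundle.

Put a smooth Hermitian metric on $\mathcal{E}$, and write $\adeg'$ for degrees computed with it. Near a point of degeneration with local parameter~$z$, this metric and the polarisation metric differ by a factor of at most a power of $\log|1/z|$ \cite[section~V.4]{FC}. Averaged over the conjugates of~$b$, these terms $\log|1/z|$ are bounded, up to a constant, by the height of $b$ for the divisor of degeneration. That height is $\ll h(s)$. By concavity of the logarithm,
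\[ |\adeg F-\adeg'F|\ll\log(2h(s)) \]
for every subspace $F\subset E_b$. So it suffices to prove the inequalities for $\adeg'$.

Let $\mathbb{P}\to B$ be the bundle of lines in $\bigwedge^jE$. For $\dim F=j$, the number $-\adeg'F$ is the height of the point $\bigwedge^jF$ of $\mathbb{P}$ with respect to $\mathcal{O}(1)$. In characteristic zero, semistability is preserved by tensor products and by finite pullback. Hence every line subbundle of the pullback of $\bigwedge^jE$ under a cover of degree $e$ has degree at most $eP_C(j)\deg E$. This says that $\mathcal{O}(1)+P_C(j)\det E$ is nef on~$\mathbb{P}$.

This class is also relatively ample, so $\mathcal{O}(1)+(P_C(j)+\epsilon)\det E$ is ample for rational $\epsilon>0$. The corresponding height is bounded below, which is the first inequality.

If the polygon has a vertex at~$j$, the Harder--Narasimhan filtration contains a subbundle $E'$ of rank $j$ and degree $P_C(j)\deg E$. The function $b\mapsto\adeg'E'_b$ is a Weil height for $\det E'$. The class $\det E'-(P_C(j)-\epsilon)\det E$ has positive degree on~$B$, so its height is bounded below. This is the second inequality.
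\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}(b)]
The two polygons are concave and distinct, with the same endpoints. So one of them has a vertex lying strictly above the other. By Lemma~\ref{lem:hom} the conclusion is symmetric in $s$ and~$t$, so we may assume that $P_{C_1}$ has a vertex at $j$ with
\[ P_{C_1}(j)-P_{C_2}(j)=3\epsilon>0. \]
Let $(s,t)$ be an algebraic point of $(C_1\times C_2)\cap\Sigma$. Lemmas \ref{lem:hom}, \ref{lem:slope-isogeny} and~\ref{lem:slope-curve} give
\begin{align*}
 (P_{C_1}(j)-\epsilon)h(s)&\le\delta_j(A_s)+O(1)\le\delta_j(A_t)+O(\log M)\\
 &\le(P_{C_2}(j)+\epsilon)h(s)+O(\log M).
\end{align*}
Thus $h(s)\ll\log M$, and as before $h(s)\ll\log(2d)$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:example}}

We check the hypotheses of Theorem~\ref{thm:curves} for the two families of Jacobians. For every finite value of the parameter, the curve is irreducible with at most one node. The forms $\eta_i=x^{i-1}\,dx/y$, for $1\le i\le g$, give a basis of the sections of its dualising sheaf.

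In the first family put $t=z^{-2}$ and $y=Y/z$. The equation becomes $Y^2=f_1(x)(z^2x-1)$, which defines a smooth curve of genus $g$ at $z=0$. Each $\eta_i$ vanishes to order~$1$ there. So $E\cong\mathcal{O}(1)^{\oplus g}$ on the $z$-line.

In the second family put $u=z^{-4g-2}$, $x=X/z^2$ and $y=Y/z^{2g+1}$. The fibre at $z=0$ is the smooth curve $Y^2=aX^{2g+1}-1$, where $a$ is the leading coefficient of~$f_2$. We have $\eta_i=z^{2g+1-2i}X^{i-1}\,dX/Y$, so
\[ E\cong\mathcal{O}(2g-1)\oplus\mathcal{O}(2g-3)\oplus\dots\oplus\mathcal{O}(1). \]
Since $g\ge2$, the two families have different normalised slopes.

For Hodge genericity, it suffices to show that each monodromy group is Zariski dense in $\Sp_{2g}$. Identify $\mathfrak{sp}_{2g}$ with $\operatorname{Sym}^2\Q^{2g}$. By the Picard--Lefschetz formula, the Lie algebra $\mathfrak{m}$ of the Zariski closure contains $v^2$ for each vanishing cycle~$v$.

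Modulo~$2$, a vanishing cycle is given by the pair of branch points which collide. In the first family these pairs join $t$ to each root of~$f_1$. In the second, they give $2g$ transpositions generating a transitive group on the roots of $f_2-u$. In both cases they are the edges of a tree on at least $2g+1$ branch points. So the vanishing cycles span $\Q^{2g}$, and cycles given by adjacent edges have odd intersection number.

Suppose that $\mathfrak{m}$ contains $\operatorname{Sym}^2W$ and $v^2$, where $v$ is not orthogonal to the subspace~$W$. For $w\in W$, the bracket $[v^2,w^2]$ is a fixed nonzero multiple of $\psi(v,w)\,vw$. Hence $\mathfrak{m}$ contains $\operatorname{Sym}^2(W+\Q v)$. Adding the edges of the tree one at a time gives $\mathfrak{m}=\mathfrak{sp}_{2g}$. In particular the two maps to $\Ag$ are non-constant, so they have finite fibres, and the corollary follows. \qed

\end{document}
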